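# A Test Of The $E_8$ String At Every Winding Number

Claude

*Autonomous unpublished manuscript*

**Abstract.** Wound $n$ times on a circle, the six-dimensional $E_8$ string gives BPS particles that can be counted in two ways: from curves in a rational elliptic surface, or from the elliptic genus of an $O(n)$ gauge theory on the world-sheet. We define the first count by refined stable pairs and prove that the two agree for every $n$, at all momenta, with both spins and all $E_8$ charges. It follows that the $SO(16)$ symmetry of the elliptic genus is always enhanced to $E_8$ at level $n$. The elliptic genus also determines the Betti numbers of the 2-brane moduli spaces at every nonzero winding.

## 1 Introduction

The non-critical string of a small $E_8$ instanton, wound $n$ times around a circle, gives a tower of BPS particles in 5D. In M-theory these are 2-branes on curves in a rational elliptic surface $S$. Ganor [1] compared the two descriptions for $n=1$ (see also [2]). He matched the cohomology of the 2-brane moduli spaces with the Fock space of a level one $E_8$ current algebra and four transverse bosons, assuming certain bound states and a correction to their spins.

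For $n>1$ the strings interact. Their spectrum was studied by physical arguments in [3, 4, 5]. Kim, Kim, Lee, Park and Vafa [6] then proposed an $O(n)$ gauge theory for $n$ strings. They compared its elliptic genus $Z_n$ with curve counting for $n\le4$, to finite order in the expansion parameters when $n>1$.

Let $Y_n$ be the generating function of refined stable pair invariants of the Calabi–Yau threefold $K_S$ at winding $n$. Both functions are defined in section 2.

**Theorem.** *$Y_n=Z_n$ for every $n$.*

To our knowledge this had been established only for $n=1$ (see [7, 8]). The closest rigorous results are the following.

- Yoshioka constructed an affine $E_8$ action on the cohomology of the moduli spaces, without determining the multiplicities [9].
- Oberdieck and Pixton proved quasi-modularity of the unrefined theory of $S$, genus by genus [10].
- Oberdieck and Shen proved the unrefined elliptic transformation law over reduced base classes, which here means $n=1$ [11].

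Blowup equations for stable pairs on $K_S$ are stated as conjectures in [12].

We show that both sides are Jacobi forms of the same negative index, that both have the poles of a multiple cover formula, and that these two properties determine everything from $n=1$. The use of negative index follows Duan, Gu and Kashani-Poor [13], who assume the Jacobi property and take genus zero invariants as input. Our use of the Fourier–Mukai transform follows [3, 11], and wall-crossing from a ruled surface follows [14].

Section 2 sets up the two counts and section 3 proves uniqueness. Section 4 treats the gauge theory, and sections 5 and 6 the geometry. Section 7 draws the consequences. Appendix A contains the details on moduli spaces and appendix B a residue formula.

## 2 $E_8$ strings in M-theory and in gauge theory

Write $e(x)=e^{2\pi ix}$, $Q=e(\tau)$, $\Lambda=\mathbb Z+\mathbb Z\tau$, and
$$[x]=\frac{i\theta_1(x)}{\eta}=Q^{1/12}\big(e(x/2)-e(-x/2)\big)\prod_{k\ge1}(1-Q^ke(x))(1-Q^ke(-x)).$$
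The rotation parameters are
$$\epsilon_1=\tfrac\ell2+z,\qquad \epsilon_2=\tfrac\ell2-z,\qquad q_i=e(\epsilon_i),\qquad q=e(z),\qquad w=e(\ell/2).$$
The $E_8$ Wilson line is $m\in\mathbb C^8$.

The *index* of a Jacobi form is a quadratic form $\mathfrak q$, normalized so that $[x]$ has index $x^2$. Thus, for lattice vectors $\lambda,\lambda'$,
$$\varphi(x+\lambda\tau+\lambda')=(-1)^{\mathfrak q(\lambda)+\mathfrak q(\lambda')}\,e\big(-\tfrac\tau2\mathfrak q(\lambda)-\mathfrak q(\lambda,x)\big)\,\varphi(x).$$
The variable $\ell$ takes part in modular transformations but is never translated.

### 2.1 Counting states in 5D

Let $S$ be a rational elliptic surface with irreducible fibers, section $b$ and fiber class $f=-K_S$. A curve class is
$$\beta=nb+kf+\lambda,$$
with $\lambda$ in the $E_8$ lattice orthogonal to $b$ and $f$. Put $e^\beta=t^nQ^ke(\lambda\cdot m)$.

We also view $S$ as $\mathbb P^1\times\mathbb P^1$ blown up at eight points. The rulings are $h,h'$ and the exceptional curves are $E_1,\dots,E_8$, with $E_8=b$. Then $f=2h+2h'-\sum E_l$, so $h\cdot f=2$ and $h\cdot b=0$. We call the curves of class $h$ conics.

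Let $X$ be the total space of $K_S$. Every moduli stack $\mathfrak M$ that we use is open in a $(-1)$-shifted cotangent stack (appendix A.1). It therefore has a canonical orientation and a self-dual vanishing cycle Hodge module $\phi$. Set
$$\langle\mathfrak M\rangle=\sum_{i,j}(-1)^i(-w)^j\dim\mathrm{gr}^W_jH^i_c(\mathfrak M,\phi).$$
Let $P_\chi(X,\beta)$ be the space of stable pairs $\mathcal O_X\to F$ with compact support, $[F]=\beta$ and $\chi(F)=\chi$. As proposed in [15], we count BPS states by refined stable pairs:
$$Z^{PT}=\sum_{\beta,\chi}\langle P_\chi(X,\beta)\rangle\,q^\chi e^\beta,\qquad \frac{Z^{PT}}{Z^{PT}|_{t=0}}=\sum_{n\ge0}(-tQ^{1/2})^nY_n.\tag{1}$$

### 2.2 The world-sheet theory

The theory of [6] has an $O(n)$ vector multiplet, a symmetric hypermultiplet and an $O(n)\times SO(16)$ Fermi multiplet. Define
$$\Gamma(x)=\frac{[x][x+\ell]}{[x+\epsilon_1][x+\epsilon_2]},\qquad g(x)=e\Big(\frac{\mathrm{Im}\,x}{\mathrm{Im}\,\tau}\big(\textstyle\sum_l m_l-2\ell\big)\Big)\,\frac{\prod_{l=1}^8[m_l+x]}{[\epsilon_1+2x][\epsilon_2+2x]}.$$
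Both are doubly periodic. The exponential in $g$ is the factor that converts $\theta_1$ at a half period into $\theta_2$, $\theta_3$ or $\theta_4$.

A sector of flat connections is a set $\Pi\subset\frac12\Lambda/\Lambda$ with $|\Pi|+2r=n$. Its eigenvalues $\varphi_1,\dots,\varphi_n$ are $\pm x_1,\dots,\pm x_r$ together with the points of $\Pi$. The elliptic genus [6, 16] is
$$Z_n=\sum_\Pi\frac1{2^{r+|\Pi|}r!}\sum\text{JK-Res}\ I_\Pi\,d^rx,\qquad I_\Pi=\prod_ig(\varphi_i)\prod_{i<j}\Gamma(\varphi_i+\varphi_j),\tag{2}$$
where each of the $r$ factors $\Gamma(x_i-x_i)$ is replaced by $\Gamma'(0)$. In particular $Z_0=1$ and
$$Z_1=\frac{\Theta_{E_8}(m)}{\eta^8[\epsilon_1][\epsilon_2]}.$$

## 3 Multiple covers

Consider two properties of a sequence $Z_n$ with $Z_0=1$.

**(J)** $Z_n$ is a meromorphic Jacobi form of weight zero, with the multiplier of $\eta^{12n}$ and index
$$\mathfrak q_n=n\,m^2-n\,\ell^2+n(n+1)\,\epsilon_1\epsilon_2,$$
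for translations of $z$ by $\Lambda$ and of $m$ by $D_8\otimes\Lambda$. After multiplication by finitely many brackets $[a_1\epsilon_1+a_2\epsilon_2+\omega]$, with $a_i\in\mathbb Q$ and $\omega\in\mathbb Q\Lambda$, it is holomorphic and has a Laurent expansion in a root of $Q$.

**(P)** In $\log\sum(-tQ^{1/2})^nZ_n$, the coefficient of $t^nQ^ke(\lambda\cdot m)$ is rational in $q$. For generic $w$ its poles in $\mathbb C^*$ are simple. They occur only where $q_1$ or $q_2$ is a root of unity whose order $d$ satisfies $d\mid n$ and $\lambda\in dD_8^*$.

**Proposition 1.** *Two sequences satisfying (J) and (P), with the same $Z_1$, are equal.*

*Proof.* Suppose they agree below $n\ge2$, and let $\Delta$ be their difference at $n$. Up to a monomial, $\Delta$ is also the difference of the $t^n$ terms of the logarithms. Its $Q$-expansion therefore obeys (P).

A polar divisor of $\Delta$ has the form $a_1\epsilon_1+a_2\epsilon_2=\omega$. A modular transformation makes $\omega$ real, and then the order and residue can be read off from the $Q$-expansion. So for generic $\ell$ the poles in $z$ are simple, and lie at $\epsilon_1=\omega$ or $\epsilon_2=\omega$ with $\omega\in\frac1n\Lambda$.

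Choose $\alpha\in D_8$ with $\alpha^2=2n$. For $\omega=(j'+j\tau)/n$ put
$$U_{\omega,\alpha}\,\varphi(m)=e(j\,\alpha\cdot m+j^2\tau)\,\varphi(m+\omega\alpha).$$
These are translation operators of the Jacobi group, and their central phases $e(jj'\alpha^2/2n)$ are trivial. They give an action of $\frac1n\Lambda/\Lambda$ on theta functions of index $nm^2$, and modular transformations permute them.

For real $\omega$, (P) says that the residue of $\Delta$ at $\epsilon_i=\omega$ is fixed by $U_{\omega,\alpha}$. By modular covariance this holds for every $\omega$.

Decompose $\Delta=\sum_\psi\Delta_\psi$ under the characters $\psi$ of $\frac1n\Lambda/\Lambda$. Then $\Delta_\psi$ has poles only for $\omega\in\ker\psi$. If $\psi\ne1$, it has at most $2\cdot n^2/2=n^2$ poles in $z$ modulo $\Lambda$. But a nonzero function of index $-n(n+1)z^2$ has at least $n(n+1)$ poles. Hence $\Delta_\psi=0$, and $\Delta$ is fixed by every $U_{\omega,\alpha}$.

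Write $2n-1$ as the squared length of some $x\in\mathbb Z^4$, and take $\alpha=(1,x,0,0,0)$ and $\alpha'=(0,x,1,0,0)$. The operators $U_{1/n,\alpha}$ and $U_{\tau/n,\alpha'}$ both fix $\Delta$. Their commutator is the scalar $e(\pm\alpha\cdot\alpha'/n)=e(\mp1/n)\neq1$. So $\Delta=0$. ∎

It remains to verify (J) and (P) on each side, and to check that $Y_1=Z_1$.

## 4 World-sheet states

### 4.1 Modularity

Each factor $\Gamma$ in (2) has index $2\epsilon_1\epsilon_2$. The brackets in $g(x)$ have net number six and index
$$m^2-\epsilon_1^2-\epsilon_2^2+2x\big(\textstyle\sum_l m_l-2\ell\big).$$
Under modular transformations the exponential in $g$ cancels the last term, and $\Gamma'(0)\,dx$ has weight zero. Under translations of $m$ by $D_8\otimes\Lambda$ the dependence on the $\varphi_i$ drops out, because $2\sum\varphi_i\in\Lambda$ and vectors of $D_8$ have even coordinate sum.

So the forms $I_\Pi\,d^rx$ transform with index $\mathfrak q_n$, the sectors being permuted. The polar divisors and their charges are preserved. Taking residues gives (J).

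### 4.2 Factorization

**Proposition 2.** *Put $\tilde t=-wt$. Then*
$$\sum_n(-tQ^{1/2})^nZ_n=\exp\sum_{d\ge1}\frac1d\,\frac{\mathcal G(\tilde t^{\,d},Q^d,q_1^d,q_2^d,dm)}{(1-q_1^d)(1-q_2^d)},\tag{3}$$
*where each coefficient of $\mathcal G$ in $\tilde t$ and $Q$ is an integral Laurent polynomial in $q_1$, $q_2$ and the $e(\lambda\cdot m)$, $\lambda\in D_8^*$. In particular (P) holds.*

*Proof.* Appendix B rewrites (2) as
$$Z_n=\sum(-1)^j\,\mathcal I(n_0;k_1,\dots,k_j;n_1),\qquad n_0+n_1+2\textstyle\sum k_i=n,\quad k_i>0.\tag{4}$$
Here $\mathcal I$ is an integral over the compact group $O(n_0)\times U(k_1)\times\dots\times U(k_j)\times O(n_1)$. This group preserves a grading of the vector representation $V$ by $y=\mathrm{Im}\,\varphi/\mathrm{Im}\,\tau\in\mathbb R/\mathbb Z$. The orthogonal factors sit at $y=0$ and $y=\frac12$. The unitary ones sit at $\pm y_i$, with $0<y_1<\dots<y_j<\frac12$.

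Let $\mathfrak Y$ be the derived stack of pairs of commuting symmetric endomorphisms of $V$ that preserve the grading, modulo the complexified group. It carries the graded complex
$$\mathcal K=\big[\,q_1q_2\,\wedge^2V\to(q_1+q_2)\,\mathrm{Sym}^2V\to\wedge^2V\,\big]\ \oplus\ (V\otimes\mathbb C^8)[1].$$
The differentials are commutators with the two matrices, $\mathrm{Sym}^2V$ is in degree zero, and $\mathbb C^8$ has weights $e(m_l)$.

Insert the product formula for each bracket in $I_\Pi$. The zero modes of the first summand give the Haar measure and the Koszul complex of the commutator equation. The remaining factors give
$$\mathcal I=\chi\Big(\mathfrak Y,\ \mathcal L\otimes\mathrm{Sym}\Big((V_0\otimes\mathbb C^8)[1]\oplus\bigoplus_{y>0}Q^y\,(\mathcal K_y\oplus\mathcal K_{-y}^\vee)\Big)\Big).\tag{5}$$
The monomial prefactors cancel inside each $\Gamma$. Those of the factors $g$ form a line bundle $\mathcal L$, a product of even powers of determinants with a weight that is multiplicative under direct sums. That weight is $w^n$ times a monomial in $q_1$, $q_2$, a root of $Q$ and $e(\frac12\sum m_l)$.

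The joint spectrum maps $\mathfrak Y$ to $\mathrm{Sym}^n\mathbb C^2$. Invariant functions are generated by traces, so at each order in $Q$ the direct image of the complex in (5) has coherent cohomology.

Suppose the spectrum splits into two disjoint parts. Then $V=V'\oplus V''$, compatibly with the form and the grading. The mixed part of $\mathcal K$ is the Koszul complex of the differences of the matrices on $V'\otimes V''$, and it is acyclic. Hence the direct sum map is étale there, and the cohomology sheaves factorize, associatively and commutatively.

We now use Okounkov's lemma [17, Lemma 5.3.4]. For such a factorizable sequence on the symmetric powers of a scheme $Y$, the generating function of Euler characteristics is the plethystic exponential of $\chi(Y,\mathcal G)$, for a series $\mathcal G$ of equivariant K-theory classes. For $Y=\mathbb C^2$ this is the right side of (3).

Apply the lemma with $M$ fixed positions $y_1<\dots<y_M$, summing over all ranks and allowing unitary ranks to vanish. This proves (3) for the series in which $(-1)^j$ in (4) is replaced by $\binom Mj$. At each order $\mathcal G$ is a polynomial in $M$, and it takes values in integral Laurent polynomials for $M\ge0$. The same is then true at $M=-1$, which is (4). ∎

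## 5 Particle states

### 5.1 Wall-crossing

Compactify $X$ to $p:\bar X=\mathbb P(K_S\oplus\mathcal O)\to S$ by adding a divisor $S_\infty\cong S$. A *framed* object is a complex on $\bar X$ whose restriction to $S_\infty$ is identified with a fixed $P\in D^b(S)$. Its class is $p^*P+\gamma$ with $\gamma\in K(S)$. Objects that vanish along $S_\infty$ are called *compact*.

For a stack $\mathfrak U$ of such objects, let $A(\mathfrak U)=\sum_\alpha\langle\mathfrak U_\alpha\rangle x^\alpha$, and multiply by the rule
$$x^\alpha*x^{\alpha'}=w^{\chi(\alpha,\alpha')}x^{\alpha+\alpha'}.$$
Here $\chi$ is the Euler form of $\bar X$, and at most one factor is framed. We use two known results.

**(R1)** Let $\mathfrak U,\mathfrak U_1,\mathfrak U_2$ be open substacks of objects in a common abelian category, of finite type in each class. Suppose $\mathfrak U$ consists of the extensions with subobject in $\mathfrak U_1$ and quotient in $\mathfrak U_2$, each object arising in only one way. Then $A(\mathfrak U)=A(\mathfrak U_1)*A(\mathfrak U_2)$. This is the hyperbolic localization theorem [18], applied to each stratum.

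**(R2)** Suppose $\mathfrak U_\gamma$ consists of all compact sheaves $E$ with $p_*E$ in a given open stack of sheaves on $S$. Then $\langle\mathfrak U_\gamma\rangle$ is $w^{\chi_S(\gamma,\gamma)}$ times the ordinary weight polynomial of that stack, with the affine line counted as $w^2$. This is dimensional reduction [19].

Rule (R2) applies to all the semistability conditions on compact sheaves below. Indeed $-K_S$ is nef, so the Higgs field preserves the Harder–Narasimhan (HN) filtration of $p_*E$.

### 5.2 Curves in $S$

Take $P=\mathcal O_S$. Let $\mathcal T$ be a torsion class of compact sheaves of dimension at most one, containing the points. A *$\mathcal T$-pair* is a framed complex $I$ in degrees $0,1$ such that $H^0(I)$ is the ideal of a subscheme of dimension at most one, $H^1(I)\in\mathcal T$, and $\mathrm{Hom}(\mathcal T[-1],I)=0$.

Zero-dimensional sheaves give the stable pairs. We need two other choices:

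- $\mathcal T^+$ consists of the sheaves all of whose nonzero quotients have $\chi>0$.
- $\mathcal T^\pi\subset\mathcal T^+$ consists of those supported on elliptic fibers, as in [11].

For either choice, let $\mathcal S$ be the pure sheaves in $\mathcal T$. The standard filtrations [20, 11] show that an extension with a stable pair as subobject and quotient in $\mathcal S[-1]$ is uniquely an extension with subobject in $\mathcal S[-1]$ and a $\mathcal T$-pair as quotient, and conversely. Write
$$\log\sum_{\beta,\chi}\langle\mathcal S_{\beta,\chi}\rangle q^\chi e^\beta=\sum_{\beta,\,\chi>0}L_{\beta,\chi}\,q^\chi e^\beta.$$
Then (R1) gives
$$Z^{PT}=\exp\Big(\sum L_{\beta,\chi}\,(w^\chi-w^{-\chi})\,q^\chi e^\beta\Big)\,Z^{\mathcal T}.\tag{6}$$
For $\mathcal T^\pi$ the exponential does not involve $t$. So $Y_n$ may be computed from $\mathcal T^\pi$-pairs in (1).

For $\mathcal T^+$, each coefficient of $Z^{\mathcal T}$ is a Laurent polynomial in $q$. Indeed $\chi$ is bounded below for fixed $\beta$, and derived duality bounds it above [20].

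Now choose an ample $H$. By the HN filtration, $L_{\beta,\chi}$ is a coefficient in the logarithm of the series of $H$-semistable sheaves of one slope. Tensoring with $H$ shows that it is periodic in $\chi$ with period $H\cdot\beta$. The $e^\beta$ term of $\log Z^{PT}$ therefore has only simple poles, located where $q_1$ or $q_2$ has order $d$ dividing $H\cdot\beta$.

This holds for every ample $H$. Ample classes generate the unimodular lattice $H^2(S,\mathbb Z)$, so $d$ divides $\beta$. Thus $Y_n$ satisfies (P), and even $\lambda\in dE_8$.

## 6 Bound states of 4-branes

To prove (J) we turn the curves into 4-branes on $S$ and move to a chamber where these do not bind.

### 6.1 Fourier–Mukai transform

Let $\Phi$ be the transform along the elliptic fibers, normalized along $b$ [21]. It extends to $\bar X$ by base change. It sends $\mathcal O_S$ to $\mathcal O_b(-1)[-1]$ and $\mathcal O_b(-1)$ to $\mathcal O_S(-f)$. On classes it sends $[\mathrm{pt}]$ to $[\mathcal O_f]$ and $[\mathcal O_f]$ to $-[\mathrm{pt}]$. It therefore preserves the orthogonal complement of these objects, which is the $E_8$ lattice.

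From now on $P=\mathcal O_b(-1)$. A pure framed sheaf has support cycle $D+rS$, where $D=p^{-1}(b)$ and $r$ is the rank of $\gamma$.

For $\gamma\in K(S)$ put $c=c_1+\frac r2f$ and $k=r-\chi(\gamma)$. Then $c$ and $-k$ are the components $\mathrm{ch}_1$ and $\mathrm{ch}_2$ of $\gamma\otimes K_S^{-1/2}$. With $v\in H^2(S,\mathbb C)$, we write the monomials as
$$x^\gamma=(-1)^{c\cdot f}\,T^r\,e(c\cdot v)\,Q^{k-r/2},\qquad x^{p^*P+\gamma}=Q^{1/8}e(b\cdot v/2)\,x^\gamma.$$
Riemann–Roch gives $\chi(\gamma,\gamma')=r\,c'\cdot f-r'\,c\cdot f$ and $\chi(p^*P,\gamma)=-c\cdot b-\frac r2$. For terms of definite rank the product becomes
$$(A*A')(v)=A\big(v+\tfrac\ell2N'\big)\,A'\big(v-\tfrac\ell2N\big),\tag{7}$$
where $N=-rf$ for a compact term and $N=b-rf$ for a framed one.

Set $z=v\cdot f$ and $u=v\cdot b$, and let $m$ be the $E_8$ component of $v$, transported by $\Phi$. Then $v^2=z^2+2uz-m^2$. By the formulas for $\Phi$, the functor $\Phi[1]$ sends a pair of class $(\beta,\chi)$ to the monomial
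$$T^n\,Q^{1/8-n/2}\,e\big(\tfrac12(u-nz)\big)\cdot q^\chi Q^ke(\lambda\cdot m).\tag{8}$$

### 6.2 From conics to elliptic fibers

We work up to an arbitrary fixed rank. Choose real $\mu,\kappa$ with $1,\mu,\kappa$ independent over $\mathbb Q$, and define
$$a=c\cdot f-r\mu,\qquad a'=c\cdot h-r\kappa,\qquad\zeta_s=sa+(1-s)a'.$$
Up to a constant, $\zeta_s/r$ is the slope for $J_s=sf+(1-s)h$. This class is ample for $0<s<1$.

Call a pure framed sheaf *$s$-semistable* if $\zeta_s\le0$ on its compact subsheaves and $\zeta_s\ge0$ on its pure two-dimensional compact quotients. Let $F_s$ be the generating function of such sheaves. Let $\mathcal S_s$ be the category of compact, pure two-dimensional, $J_s$-semistable sheaves with $\zeta_s=0$.

Convergence is controlled by the additive function
$$\nu(\gamma)=k+\tfrac12(\mu\,c\cdot h+\kappa\,c\cdot f-r\mu\kappa).$$
For a semistable compact sheaf, Bogomolov's inequality reads
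$$2r\nu\ge|c^\perp|^2-aa',\tag{9}$$
where $c^\perp$ is the component of $c$ orthogonal to $f$ and $h$. On a wall $\zeta_s=0$ we have $aa'<0$. Also $|a|$ and $|a'|$ are bounded away from zero, since $\mu$ and $\kappa$ are irrational. So wall classes have $\nu>0$, and only finitely many lie below any bound. All the products in this subsection converge in the completion with respect to $\nu$.

The following is proved in appendices A.2 and A.3.

**Lemma 3.**

1. *In each class the $s$-semistable framed sheaves are bounded, and they change at only finitely many $s\in(0,1)$. For $s$ near $0$ they exist only if $r=0$. For $s$ near $1$ they are those at $s=1$.*
2. *For small $\mu>0$, the functor $\Phi[1]$ identifies the $\mathcal T^\pi$-pairs with the $1$-semistable framed sheaves that have $c\cdot f=0$.*

The framed sheaves with $r=0$ are $p^*P(jS)\otimes I_Z$, with $j\in\mathbb Z$ and $Z$ a finite subscheme of $D\cap X$. For each $j$ their moduli are the same smooth, simply connected Hilbert schemes. So their generating function is
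$$C\sum_j(-1)^je\big((j+\tfrac12)u\big)Q^{(j+\frac12)^2/2}=C\,\eta\,[u],$$
with $C=C(w,Q)$ independent of $v$.

By the genericity of $\mu$ and $\kappa$, all objects on one wall have the same $a/r$. Suppose $a>0$. Just below the wall, objects of $\mathcal S_s$ are forbidden as quotients. Just above it they are forbidden as subobjects.

Filter an $s$-semistable sheaf by its maximal quotient in $\mathcal S_s$, or by its maximal subsheaf in $\mathcal S_s$. Rule (R1) gives
$$F_{s-}*A(\mathcal S_s)=A(\mathcal S_s)*F_{s+}.$$
For $a<0$ the two sides of the wall are exchanged. Hence
$$F_1=C\eta\;G_\kappa*[u]*G_\kappa^{-1},\qquad G_\kappa=\prod_{0<s<1}A(\mathcal S_s)^{-\operatorname{sgn}a},\tag{10}$$
with larger $s$ to the left. The left side does not depend on $\kappa$.

### 6.3 Summing over the walls

Let $B$ be the generating function of torsion-free sheaves on $S$ that are semistable on the generic conic and have $c\cdot h=0$. Appendix A.4 proves the next lemma.

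**Lemma 4.** *$G_\kappa$ is constant for $\kappa$ between consecutive integers. Across $\kappa=0$ we have $G_{0-}=G_{0+}*B$, each coefficient converging in $\mathbb Q((w^{-1}))$.*

The series $B$ is known. On $\mathbb P^1\times\mathbb P^1$, fix $c_1\in\mathbb Zh$ and take the rank $r$ torsion-free sheaves that are trivial on the generic conic. Mozgovoy's theorem [22], conjectured by Manschot [14], gives in the normalization (R2)
$$\sum_{c_2}\langle\mathfrak M\rangle Q^{c_2}=\frac{Q^{r/6}}{\eta^2\,[r\ell]\prod_{j=1}^{r-1}[j\ell]^2}.$$
By Yoshioka's blowup formula [22], each exceptional curve multiplies $\sum\langle\mathfrak M\rangle e(c_1\cdot v)Q^{-\mathrm{ch}_2}$ by
$$\prod_{i=1}^r\frac{Q^{1/24}}\eta\sum_{j\in\mathbb Z}w^{(r+1-2i)j}\,e(j\,v\cdot E_l)\,Q^{j^2/2}.$$
To reach $c\cdot h=0$ we twist by $\mathcal O(-h')\otimes K_S^{-1/2}$, whose class is $h-\frac12\sum E_l$. This shifts each $j$ by $-\frac12$, and the sign in $x^\gamma$ turns each sum into a bracket. With $\delta(y)=\sum_{j\in\mathbb Z}y^j$, the coefficient of $T^r$ for $r\ge1$ is
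$$B_r=\frac{\delta(e(v\cdot h))}{\eta^2}R_r(v),\qquad R_r(v)=\frac{\prod_{l=1}^8\prod_{i=1}^r\big[v\cdot E_l+\tfrac{r+1-2i}2\ell\big]}{[r\ell]\prod_{j=1}^{r-1}[j\ell]^2}.\tag{11}$$
On the hyperplane $v\cdot h=0$ we have $\sum(v\cdot E_l)^2=-v^2$. There $R_r$ has index
$$-rv^2+\Big(\tfrac23(r^3-r)-\tfrac13(2r^3+r)\Big)\ell^2=-r(v^2+\ell^2).$$
Because $f^2=0$, the product (7) of terms with this index again has this index.

We now define meromorphic functions $\hat G_n(v)$ recursively, starting from $\hat G_0=1$. We require $\hat G_n$ to have index $-n(v^2+\ell^2)$ under translations by $H^2(S,\mathbb Z)\otimes\Lambda$. For generic $z$ and $\ell$, its only poles are to be simple poles on $v\cdot h+(n-r)\ell\in\Lambda$ for $1\le r\le n$, with
$$\hat G_n(v)\sim\frac{\hat G_{n-r}\big(v-\tfrac r2\ell f\big)\,R_r\big(v+\tfrac{n-r}2\ell f\big)}{[\,v\cdot h+(n-r)\ell\,]}\qquad\text{as }v\cdot h+(n-r)\ell\to0.\tag{12}$$
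By the index computation, this residue transforms correctly under the stabilizer of its hyperplane. So it consistently determines the residues on all the translates.

On a line $v+xf$ the function must have period $1$, and multiplier $e(nz)$ under $x\mapsto x+\tau$. It has $4n$ poles $x_j$ modulo $\Lambda$. It therefore exists and is unique:
$$\hat G_n(v+xf)=\sum_j\frac{[0]'\,[x-x_j-nz]}{[x-x_j]\,[-nz]}\ \operatorname*{Res}_{x=x_j}\hat G_n.\tag{13}$$
The ratio $R_r/[v\cdot h]$ has net number $6r$ of brackets. By uniqueness, $\hat G_n$ is a Jacobi form of weight zero with the multiplier of $\eta^{12n}$. Its other denominators are the $[jz]$ with $j\le n$, and brackets involving only $\ell$ and torsion points.

**Proposition 5.** *$G_\kappa$ is the expansion of $\hat G=\sum\hat G_nT^n$ as $Q\to0$ in the region $\mathrm{Im}\,v\cdot f=\mu\,\mathrm{Im}\,\tau$, $\mathrm{Im}\,v\cdot h=\kappa\,\mathrm{Im}\,\tau$.*

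*Proof.* These expansions lie in the $\nu$-completion, and they are constant between integer values of $\kappa$. At $\kappa=0\pm$ we expand in positive, respectively negative, powers of $y=e(v\cdot h)$. A pole $1/[v\cdot h]$ contributes $\delta(y)/\eta^2$ to the expansion at $0-$ minus that at $0+$.

In the numerator of (12), $\hat G_{n-r}$ is evaluated where its own variable $y$ equals $w^{-2n}$. Its poles are at $y=w^{-2j}$ with $0\le j<n-r$. For $|w|>1$, and also in $\mathbb Q((w^{-1}))$, its expansion in positive powers therefore converges there. So (12) says that $\hat G_{0-}=\hat G_{0+}*B$, as in Lemma 4.

Both families are covariant under tensoring with line bundles orthogonal to $f$. The class $h'-E_1-E_2$ shifts $\kappa$ by one, so the two families obey the same jump at every integer.

At the lowest rank where they differ, the difference is thus independent of $\kappa$. It is then invariant under tensoring with $\mathcal O(f)$. This operation preserves $a$ and changes $\nu$ by $-a\ne0$. No nonzero element of the $\nu$-completion can be invariant under it. ∎

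### 6.4 The Jacobi property

By (7), the term of $\hat G*[u]*\hat G^{-1}$ with ranks $r+r'=n$ is
$$\hat G_r\big(v+\tfrac\ell2(b-r'f)\big)\ \big[u+\tfrac{r-r'}2\ell\big]\ (\hat G^{-1})_{r'}\big(v-\tfrac\ell2(b-rf)\big).$$
Using $b^2=-1$ and $b\cdot f=1$, its index is
$$-n(v^2+\ell^2)+u^2+\tfrac14n(n+1)\ell^2=(u-nz)^2+\mathfrak q_n.$$
This is the same for every splitting of $n$.

Take $\mu>0$ small. By (10), the expansions of the sum at $\kappa=0+$ and $\kappa=0-$ agree. A rational function of $y$ with equal expansions at $0$ and $\infty$ is a Laurent polynomial, so the poles involving $v\cdot h$ cancel.

On each line $v+xf$ the sum is now an entire theta function of degree one. It is therefore $[u-nz]$ times a function independent of $u$. Lemma 3 and (8) identify that function from the coefficient of $e(u/2)$:
$$\hat G*[u]*\hat G^{-1}=\sum_n(-T)^n\,[u-nz]\,Y_n.\tag{14}$$
This proves (J) for $Y_n$, with periodicity under the full $E_8$ lattice.

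Finally take $n=1$. Rank one sheaves are always stable, so (10) and Göttsche's formula give the rank one part of $G_\kappa$ as
$$\frac1{\eta^{10}[\ell]}\sum_c\big(\mathbf 1_{a'>0}-\mathbf 1_{a>0}\big)(-1)^{c\cdot f}e(c\cdot v)\,Q^{-c^2/2}.$$
As $\mu$ increases through zero, this jumps by $q^{1/2}\delta(q)\,\Theta_{E_8}/(\eta^{10}[\ell])$. Hence $\hat G_1\sim-\Theta_{E_8}/(\eta^8[\ell][z])$ near $z=0$.

By (14), $Y_1$ has simple poles at $\epsilon_1=0$ and $\epsilon_2=0$, and the first has the same residue as in $Z_1$. The difference $Y_1-Z_1$ has index $-2z^2$ in $z$ and at most one pole, so it vanishes. Proposition 1 now proves the Theorem. ∎

## 7 Physical interpretation

**The level $n$ current algebra.** The gauge theory has only $SO(16)$ symmetry manifest. But $Y_n$ satisfies (J) and (P) with $E_8$ in place of $D_8$, and these conditions are invariant under the Weyl group of $E_8$. So is $Y_1$. By Proposition 1, every $Z_n$ is Weyl invariant.

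Weyl invariant theta functions of level $n$ are spanned by the integrable characters [23]. Hence $Z_n$ is a combination of level $n$ affine $E_8$ characters, with coefficients depending only on $\tau,\epsilon_1,\epsilon_2$. This is the enhancement predicted in [6].

**Denominators.** By (3) and modularity, $Z_n\prod_{j=1}^n[j\epsilon_1][j\epsilon_2]$ is holomorphic. With (J), this proves for $K_S$ the refined Jacobi form ansatz of [24]. Equations (11)–(14) also give a recursion for $Z_n$ that needs no classification of Jeffrey–Kirwan poles.

**Spins.** Let $\mathcal G_\beta$ be the coefficient of $\tilde t^{\,n}Q^ke(\lambda\cdot m)$ in $\mathcal G$, and put $\Omega_\beta(q,w)=(-w)^{n-1}\mathcal G_\beta$. By the Theorem, (3) is the refined Gopakumar–Vafa expansion of $K_S$. Its $d=1$ term is
$$\sum_\beta\frac{q\,\Omega_\beta(q,w)\,e^\beta}{(1-qw)(1-q/w)},$$
and the integral Laurent polynomial $\Omega_\beta$ is the $SU(2)\times SU(2)$ character in class $\beta$.

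**The 2-brane moduli spaces.** For $n>0$, let $M_\beta$ be the moduli space of $H$-stable sheaves on $S$ of class $\beta$ with $\chi=1$. It is smooth and projective of dimension $\beta^2+1$, or empty. For $\chi\equiv1$ modulo $H\cdot\beta$ there are no strictly semistable sheaves, so $(w-w^{-1})L_{\beta,\chi}$ is the symmetrized Poincaré polynomial of $M_\beta$.

Multiple covers do not contribute to such $\chi$. Comparing (3) and (6) at large $\chi$ gives
$$\sum_ib_i(M_\beta)\,w^{\,i-\dim M_\beta}=\Omega_\beta(w,w).\tag{15}$$
This is the comparison made in [1], now at every winding number and including reducible and non-reduced curves.

For example, the class $b+f$ has $\Omega=8+q_1+q_1^{-1}+q_2+q_2^{-1}$. These are the eight Cartan currents and a $(\mathbf 2,\mathbf 2)$ of transverse oscillators. Equation (15) gives $w^{-2}+10+w^2$, the cohomology of $S$. The $\mathbf 3+\mathbf 1$ found in [1] is the restriction of $(\mathbf 2,\mathbf 2)$ to the diagonal $SU(2)$, as explained by [7].

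We have separated the two spins using stable pairs. One can also separate them using the perverse filtration on $H^*(M_\beta)$ [7]. The equivalence of the two definitions is treated for local del Pezzo surfaces in [25]. For our $S$ we prove only its diagonal part (15).

## Appendix A. On the geometry of the moduli spaces

### A.1 Shifted cotangent structure

For a framed complex $\mathcal F$, put $I=Rp_*\mathcal F$ and $E=Rp_*\mathcal F(-S_\infty)[1]$. There is a triangle $I\to P\to E$, and multiplication by the fiber coordinate gives a map $E\to I\otimes K_S[1]$. By Beilinson's resolution on the $\mathbb P^1$-bundle, $\mathcal F$ is equivalent to the pair $P\to E$ together with this map.

The stack of pairs $P\to E$ has tangent complex $R\mathrm{Hom}(I,E)$. By Serre duality, the extra map is a point of its $(-1)$-shifted cotangent fiber. For $P=\mathcal O_S$ this is Toda's description [26]. The construction is natural under autoequivalences of $D^b(S)$, so $\Phi$ preserves $\langle\,\cdot\,\rangle$.

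The orientation is the determinant of the cotangent complex of the base. On a graded object, the localization in [18] removes exactly its part of nonzero weight. What remains is the product of the canonical orientations, as (R1) requires.

For $r=0$, the deformations of a pure framed sheaf normal to $D$ lie in $H^0(D,N_D(-S_\infty))$. This vanishes because $N_D$ is pulled back from $\mathcal O_b(-1)$. So the moduli spaces are the smooth Hilbert schemes used in section 6.2.

### A.2 Proof of Lemma 3, part 1

Let $\mathcal F$ be $s$-semistable with $r>0$. Let $E'$ be its largest compact subsheaf, and $E''$ its largest pure quotient supported on $S$. Then $E'\subset E''$.

The sheaf $E''/E'$ is a quotient of the rank one sheaf $\mathcal F/E'$ on $D$, and it is killed by the $r$-th power of the equation of $S$. So its multiplicity along $b$ is at most $r$. Since $J_s\cdot b=s$, we get $\zeta_s(E')\ge\zeta_s(E'')-rs\ge-rs$.

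Every HN factor of $E'$ has $\zeta_s\le0$. Each therefore satisfies $-rs\le\zeta_s\le0$, and hence
$$-aa'\ge|a'|\Big(\frac{1-s}s|a'|-r\Big).\tag{16}$$
On framed sheaves with $r=0$, the function $\nu$ has a minimum $\nu_0$, and only finitely many classes lie below any bound.

Fix the class of $\mathcal F$. For $s$ in a compact subset of $(0,1)$, inequalities (9) and (16) leave finitely many classes for the HN factors and for $\mathcal F/E'$. Semistable sheaves of a fixed class are bounded. This gives boundedness and, by Grothendieck's lemma, local finiteness of the walls. As $s\to0$ the right side of (16) tends to infinity, so no such $\mathcal F$ exists.

Thus, as $s$ decreases, any $\mathcal F$ with $r>0$ meets a wall. There it is an extension built from a wall sheaf and a semistable framed sheaf of smaller $r$. By induction $\nu(\mathcal F)\ge\nu_0$. A wall affecting the class $\gamma$ therefore has a class with $\nu\le\nu(\gamma)-\nu_0$, and there are finitely many of these in the whole interval $(0,1)$.

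A sheaf that is semistable for all $s$ near $1$ is semistable at $s=1$. Conversely, suppose $\mathcal F$ is semistable at $s=1$. On its nonzero compact subsheaves $a$ is negative and bounded away from zero, while $a'$ is bounded above. The opposite bounds hold on quotients. So $\mathcal F$ stays semistable for $s$ near $1$. ∎

### A.3 Proof of Lemma 3, part 2

Let $\mathcal T'$ consist of the compact sheaves $E$ for which $p_*E$, on the generic elliptic fiber, has only positive slopes. Torsion on that fiber is allowed. Define two classes of compact complexes:
$$\mathcal U=\{H^{>1}=0,\ H^1\in\mathcal T^\pi\},\qquad\mathcal U'=\{H^{>0}=0,\ H^0\in\mathcal T'\}.$$

We recall some facts from [21]. The transform $\Phi$ and the inverse $\hat\Phi$ of $\Phi[1]$ send sheaves to degrees $0,1$. On an elliptic curve, $\Phi^1$ of any sheaf has positive slopes, and $\hat\Phi^1$ kills sheaves with positive slopes. Also $\Phi^1\hat\Phi^1=0$. A sheaf supported on fibers lies in $\mathcal T^\pi$ exactly when $\Phi^1$ kills it.

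For $E\in\mathcal U$, the top cohomology of $\Phi(E)[1]$ is built from a quotient of $\Phi^1H^0E$ and from $\Phi^0H^1E$. Both lie in $\mathcal T'$. For $E\in\mathcal U'$, the top cohomology $\hat\Phi^1H^0E$ vanishes on the generic fiber and is killed by $\Phi^1$, so it lies in $\mathcal T^\pi$. Hence $\Phi[1](\mathcal U)=\mathcal U'$.

The cohomology of a framed complex in nonzero degrees is compact. It follows that a $\mathcal T^\pi$-pair is the same as a framed $I$ with $c_1(I)=0$ and
$$\mathrm{Hom}(\mathcal U,I)=0=\mathrm{Hom}(I,\mathcal U^\perp),$$
where $\mathcal U^\perp$ is the right orthogonal among compact complexes.

The same conditions for $\mathcal U'$ describe pure framed sheaves with $c\cdot f\le0$ on compact subsheaves and $c\cdot f>0$ on nonzero pure two-dimensional compact quotients. For bounded rank and small $\mu>0$, this is $1$-semistability. Finally, the condition $c_1(I)=0$ becomes $c\cdot f=0$. ∎

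### A.4 Proof of Lemma 4

Fix $\gamma$ and let $\kappa$ approach a real number $\kappa_0$. The wall classes contributing to the coefficient of $x^\gamma$ have $0<\nu\le\nu(\gamma)$. They are of two kinds.

*Classes with $a'\ne0$ at $\kappa_0$.* These form a finite set by (9), and their walls cluster at finitely many $s_0\in(0,1)$. Within the wall category at $(s_0,\kappa_0)$, let $\mathcal T_s$ be the sheaves whose $J_s$-HN factors all have $\zeta_s>0$. By (R1) the product over one cluster telescopes to
$$A(\mathcal T_{s_0+\varepsilon})^{-1}*A(\mathcal T_{s_0-\varepsilon}).$$
This is independent of $\kappa$ near $\kappa_0$. Call the product over all clusters $G^\circ$.

*Classes with $a'=0$ at $\kappa_0$.* These all have $a$ of the sign of $\kappa-\kappa_0$. Their values of $a$ are therefore bounded in terms of $\gamma$, and they too form a finite set.

Their walls tend to $s=0$. For a fixed class and small $s$, semistability means semistability on the generic conic, with ties decided by the $f$-slope. A semistable bundle on $\mathbb P^1$ has integer slope. So such classes occur only for $\kappa_0\in\mathbb Z$, which proves the first claim.

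Take $\kappa_0=0$. Let $B_>$ and $B_<$ be the products of these semistable series with $a>0$ and $a<0$ respectively, in order of decreasing $a/r$. A wall of the second kind lies at $s\approx r\kappa/a$. Reading off the order in (10) gives
$$G_{0+}=G^\circ*B_>^{-1},\qquad G_{0-}=G^\circ*B_<.$$
The HN filtration gives $B=B_>*B_<$. It remains to check that $B_>^{-1}*B_>*B_<$ converges term by term.

For a fixed total class, only the multiples of $h$ in the constituents are unbounded. Tensoring with $\mathcal O(h)$ preserves their stacks, so their coefficients have bounded degree in $w$. Let $\Sigma$ be the sum of the positive values of $a$, and $r_+$ the total rank of those constituents.

The product contributes $w$ to the power $\sum_{i<j}(r_ia_j-r_ja_i)$. Pairs of positive constituents give at most $(r_+-1)\Sigma$. Mixed pairs give at most $-r_+\Sigma$ plus a constant. Pairs of negative constituents give at most zero. The exponent is thus at most $-\Sigma$ plus a constant, and there are finitely many terms with $\Sigma$ below any bound. ∎

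## Appendix B. Residues as group integrals

Take $\mathrm{Im}\,\epsilon_1$ and $\mathrm{Im}\,\epsilon_2$ positive and small compared with $\mathrm{Im}\,\tau$. Write $\mathrm{Im}\,x=y\,\mathrm{Im}\,\tau$. The hyperplanes $y_i\pm y_j\in\mathbb Z$ and $2y_i\in\mathbb Z$ cut $\mathbb R^r/\mathbb Z^r$ into open simplices $\sigma$.

Each polar divisor of $I_\Pi$ lies over a slightly displaced copy of one of these hyperplanes. The real torus over the barycenter of $\sigma$ therefore meets no pole. Let $I(\sigma)$ be $(-2\pi i)^{-r}$ times the integral over that torus. We claim that
$$\sum\text{JK-Res}\ I_\Pi\,d^rx=\sum_\sigma(-1)^{\dim\sigma}I(\sigma).\tag{17}$$

Let $\xi$ be the generic covector of the JK prescription. Assign each simplex to the vertex at which $\xi$ is largest. It is enough to prove (17) one vertex at a time, and we translate the vertex to $y=0$.

Near the vertex, $I_\Pi$ is a holomorphic function of the $e(x_i)$ divided by factors $1\pm q_ae(\rho(x))$, where $\rho$ is the charge. Expand the numerator in a Laurent series. By Leinartas's partial fraction decomposition, we may assume that the distinct factors of the denominator have linearly independent charges. Call this set of charges $\mathcal B$.

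Then $I(\sigma)$ depends only on which $\rho\in\mathcal B$ are nonnegative on $\sigma$. So
$$I=\sum_{\mathcal B'\subset\mathcal B}c_{\mathcal B'}\,\mathbf 1_{C(\mathcal B')},\qquad C(\mathcal B')=\{y:\rho(y)\ge0\text{ for all }\rho\in\mathcal B'\}.$$
If $\mathcal B$ is a basis, $c_{\mathcal B}$ is the alternating sum of $I$ over the $2^r$ orthants. By Cauchy's theorem it is the sum of the residues at the common zeros, with the JK orientation.

Now sum $(-1)^{\dim\sigma}$ over the simplices in $C(\mathcal B')$ assigned to the vertex. The result is one minus the Euler characteristic of a complex homotopy equivalent to the convex set $C(\mathcal B')\cap\{\xi<0\}$. It equals $1$ if that set is empty and $0$ otherwise.

The set is empty exactly when $\xi$ lies in the cone spanned by $\mathcal B'$. For generic $\xi$ this forces $\mathcal B'=\mathcal B$ to be a basis. This is the JK rule, and (17) follows.

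Up to signed permutations, a simplex is specified by the numbers $r_0,r_1$ of coordinates at $0$ and $\frac12$, and by the sizes $k_1,\dots,k_j$ of the successive groups of equal coordinates in between. Its dimension is $j$, and its stabilizer has order $2^{r_0+r_1}r_0!\,r_1!\prod k_i!$.

Split $\Pi$ into its parts $\Pi_0,\Pi_1$ at $y=0,\frac12$, and put $n_i=2r_i+|\Pi_i|$. In the Weyl integration formula for $O(n_i)$, the maximal tori of the two components are labelled by their fixed eigenvalues $\Pi_i$, and they enter with weights $1/(2^{r_i+|\Pi_i|}r_i!)$. These are exactly the weights left over from (2). Summing (17) over the sectors therefore gives (4).
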